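\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}[lem]{Definition}
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newenvironment{proof}{\noindent\textbf{Proof.}}{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}
\title{Virtually CAT(0) groups and the conjugacy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a torsion free group with unsolvable conjugacy problem which has a CAT(0) subgroup of index 6. Thus no notion of non positive curvature which includes the CAT(0) groups and is invariant under quasi-isometry, or just under commensurability, can imply solvability of the conjugacy problem. We also show that a virtually CAT(0) group can have infinitely many conjugacy classes of elements of finite order.
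\end{abstract}

\section{Introduction}

A CAT(0) group, meaning one with a geometric action on a CAT(0) space, has many of the good features of a hyperbolic group. In particular it has solvable conjugacy problem and only finitely many conjugacy classes of finite subgroups (\cite{bh} III.$\Gamma$.1.12 and II.2.8). What it lacks is a definition that survives a quasi-isometry.

The search for a quasi-isometry invariant form of non positive curvature is the starting point of Button's paper \cite{but}. As a first step it is proposed there to replace a property by its virtual version, which repairs any failure of invariance under commensurability. For hierarchically hyperbolic groups such a failure was found in \cite{ps}, and \cite{but} uses the groups of \cite{lm} to show that the virtual version is still not preserved by quasi-isometry. For CAT(0) groups it has long been asked whether any repair is needed: the question of whether a virtually CAT(0) group is CAT(0) is recorded as open in \cite{but} and again in \cite{ahv}.

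Behind this lies the question of how much of the theory an invariant notion could retain. The conjugacy problem can be unsolvable in combable groups \cite{brid} and in groups with quadratic Dehn function \cite{os}, but one might hope that these classes are simply too large. It is also known from \cite{cm} that solvability need not pass to a finite extension, though those examples do not come from non positive curvature.

In this paper we show that the conjugacy problem is lost at the very first step. Theorem \ref{main} gives a torsion free CAT(0) group $H$ and a semidirect product $H\rtimes\Z/6$ in which there is no algorithm to decide conjugacy with one fixed element of order 6. This group also has infinitely many conjugacy classes of elements of order 6. In Corollary \ref{tf} we obtain a torsion free virtually CAT(0) group with unsolvable conjugacy problem. Hence no commensurability invariant property of CAT(0) groups implies solvability of the conjugacy problem (Corollary \ref{nogo}). In particular a virtually CAT(0) group need not be CAT(0), or even semihyperbolic in the sense of \cite{ab}.

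Our finite order elements are of the kind found by Leary and Nucinkis \cite{ln} and Leary \cite{leary} in finite extensions of Bestvina - Brady groups \cite{bb}. If $\Z/6$ acts without a fixed point on a flag complex $L$, as in the examples of Conner and Floyd \cite{cf}, then the associated group has an element of order 6 at each of infinitely many heights. We glue such groups together so that conjugation changes the height according to the moves of a register machine. The device of multiplying exponents while preserving lengths is suggested by Wise's non-Hopfian group \cite{wise}, and the encoding of the machine is that of Minsky \cite{min} and Conway \cite{con}.

The difficulty is to make the torsion free subgroup CAT(0). For this $L$ needs a CAT(0) metric with no obtuse dihedral angles, and the triangulation must be invariant under $\Z/6$ even though the metric cannot be. Section 2 contains some elementary facts about orthoschemes, which are our non-obtuse simplices. In Section 3 we prove Theorem \ref{sub}, which says that a single invariant subdivision of a complex can be realised by orthoschemes in every one of a compact family of metrics. That one simplex can be cut into orthoschemes is a conjecture of Hadwiger, proved recently in \cite{ortho}. We need a face to face, simultaneous and equivariant statement, so we give an independent proof.

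In Section 4 we show that the Bestvina - Brady level sets built on a convex complex of orthoschemes are locally CAT(0). In dimension 2 such metrics were studied by Crisp \cite{crisp}. The groups are then constructed in Section 5.

\section{Orthoschemes and centred complexes}

All simplicial complexes here are finite. The {\bf carrier} of a point is the smallest simplex containing it. A {\bf flat metric} on a complex is a choice of squared edge lengths making each simplex a non degenerate Euclidean simplex. The flat metrics form an open convex cone. A complex is {\bf ordered} if the vertices of its simplices are given compatible linear orders, and the {\bf legs} of a simplex $x_0<\dots<x_k$ are the vectors $x_i-x_{i-1}$. We write its points as $x_0+\sum y_i(x_i-x_{i-1})$ with $1\geq y_1\geq\dots\geq y_k\geq 0$.

\begin{defn}
A complex with a flat metric is {\bf right} if there is a function $r$ on its vertices with $|x-y|^2=|r(x)-r(y)|$ for every edge $xy$.
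\end{defn}
If we order by $r$ then the legs of each simplex are mutually orthogonal, so it is an orthoscheme. The outward normals to its facets have pairwise non positive inner products. A product of right complexes, triangulated using the product order, is right for the sum of the two functions $r$.

Being right is a closed condition, so we need an open substitute, which is a weighted form of the well centred triangulations of \cite{vhgr}. Give each vertex $v$ a real weight $w(v)$ and call $|x-v|^2-w(v)$ the power of $x$ from $v$. The {\bf centre} $c_\sigma$ of a simplex $\sigma$ is the point of its affine span with the same power $r_\sigma$ from all of its vertices. For a face $\tau$ of $\sigma$, the orthogonal projection of $c_\sigma$ to the span of $\tau$ is $c_\tau$, and $|c_\sigma-c_\tau|^2=r_\sigma-r_\tau$.

We call a weighted complex {\bf centred} if each $c_\sigma$ is in the interior of $\sigma$. This is an open condition on lengths and weights. The derived subdivision of a centred complex, formed using the centres, is right. Conversely we have:

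\begin{lem}\label{cent}
A right complex with $r\geq 0$ is centred for the weights $r+2\kappa e^{-r}$, where $0<\kappa<1$. The centre of each simplex has coordinates $\kappa>y_1>\dots>y_k>0$.
\end{lem}
\begin{proof}
Equating the powers from $x_{i-1}$ and $x_i$ shows that $y_i$ is the average slope of the strictly concave function $-\kappa e^{-r}$ on $[r(x_{i-1}),r(x_i)]$.
\end{proof}

Say that a complex is {\bf $(C,\epsilon)$-right} if there is a function $r$ from its vertices to $[0,C]$ such that, on each edge, $|r(x)-r(y)|$ is at least $1/C$ and is within $\epsilon$ of $|x-y|^2$. If $\epsilon$ is small in terms of $C$ and the dimension then, by Lemma \ref{cent}, its simplices with the weights $r+e^{-r}$ lie in a compact set of centred simplices.

The next two lemmas provide long thin centred simplices.

\begin{lem}\label{join}
In a Euclidean space take a centred weighted simplex $s$ and a right simplex $d$ with $r\geq 0$ and least vertex $o$. Suppose that $s\cup\{o\}$ lies in an affine subspace orthogonal to $d$. Form the join of $d\times\{0\}$ and $s\times\{h\}$, with weights $r+2\kappa e^{-r}$ on $d$ and $w-(1-2\lambda)h^2$ on $s$. If $(s,d)$ ranges over a compact set then there are $\lambda\in(0,1)$ and $h_0$ such that the join is centred whenever $h\geq h_0$ and $0<\kappa\leq\lambda/2$.
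\end{lem}
\begin{proof}
Write the centre as $(1-\mu)(p,h)+\mu(q,0)$ with $p,q$ in the spans of $s,d$, and let $o'$ be the projection of $o$ to the span of $s$. Projecting to the two faces gives
\[(1-\mu)p+\mu o'=c_s,\qquad \mu(q-o)=c_d-o.\]
Comparing powers from a vertex of each gives $\mu=\lambda+O(h^{-2})$. Thus $p$ is interior to $s$ if $\lambda$ is small and $h$ is large, and $q$ is interior to $d$ by Lemma \ref{cent} because $\kappa<\mu$. Any face of the join is a face of $s$, a face of $d$ or a join of the same kind.
\end{proof}

\begin{lem}\label{cone}
Let $s_N$ be weighted simplices converging to a centred simplex $s$, and let $a_N$ be at squared distance $N^2+O(1)$ from each vertex of $s_N$. If $a_N$ has weight $N^2-2N$ then the cone from $a_N$ on $s_N$ is centred for large $N$.
\end{lem}
\begin{proof}
The cones converge to the orthogonal product $s\times[0,\infty)$. If $v$ is a vertex of $s_N$ then the centre $c$ satisfies $\ip{c-v}{a_N-v}=N+O(1)$, so it converges to $(c_s,1)$. The same applies to each face containing $a_N$.
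\end{proof}

Finally, for an ordered complex $M$ and an even integer $N$, let $M[N]$ be the subdivision obtained by cutting each simplex along the hyperplanes $Ny_i\in\Z$ and $N(y_i\pm y_j)\in 2\Z$. Each small simplex starts at a point with all $Ny_i$ even and changes the coordinates by $\pm1/N$ one at a time. So $M[N]$ is ordered and its legs are $\pm1/N$ times legs of $M$.

Suppose that $M$ has a metric, Riemannian on each simplex, in which the legs everywhere have lengths in $[1/C,C]$ and pairwise inner products of size at most $\epsilon$. Then $M[N]$ scaled by $N$ is $(C',C'\epsilon+o(1))$-right as $N\to\infty$, where $C'$ depends only on $C$ and the dimension. Indeed we can take $r(p)$ to be the sum of the squared lengths at $p$ of those legs of the carrier of $p$ for which $Ny_i(p)$ is odd.

\section{Simultaneous subdivision into orthoschemes}

Throughout this section $Q$ is a finite group. If it acts simplicially on a complex $P$ then it acts on the flat metrics $\theta$ of $P$. By a {\bf family} of objects indexed by $\theta$ we always mean one that is continuous in $\theta$ and equivariant for the simultaneous action on $\theta$ and the objects. We do not ask that $Q$ fixes any given $\theta$.

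\begin{thm}\label{sub}
Let $\Theta$ be a compact $Q$-invariant set of flat metrics on $P$. There is an invariant subdivision $M$ of $P$ and a family of homeomorphisms $\phi_\theta$ of $P$, linear on the simplices of $M$ and preserving each simplex of $P$ and its orientation, such that $\phi_\theta(M)$ is right in the metric $\theta$ for a family of functions $r_\theta$. Moreover $M$ is the derived subdivision of a $Q$-complex and $r_\theta$ induces the usual order by dimension.
\end{thm}

We use induction on $n=\dim P$, the cases $n\leq 1$ being clear. We may enlarge $\Theta$ to a convex polytope, which then contains a metric $\theta_0$ fixed by $Q$.

Suppose that a complex $M$ is identified topologically with $P$ so that each simplex $\sigma$ of $P$ becomes a subcomplex $M_\sigma$. A {\bf placement} of $M$ is a map to $P$ which sends each $M_\sigma$ into $\sigma$ and is an orientation preserving $C^1$ immersion on each top simplex of $M_\sigma$. A placement is automatically a homeomorphism. Indeed by induction it is one on the boundary of $M_\sigma$, so it has degree one on $M_\sigma$, and it is finite to one with positive local degrees. We use the same word for complexes of convex cells and for the pieces into which we will cut $P$. To {\bf straighten} a placement is to replace it by the linear map which agrees with it on vertices.

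It is enough to find a $Q$-complex with a family of linear placements and weights that are centred. We then pass to the derived subdivision and use $\theta_0$ to identify this with a subdivision of $P$.

\subsection{Products}

The inductive hypothesis is used only in the following lemma. Let $E$ be a flag $Q$-complex of dimension less than $n$ and let $D$ be an ordered complex with trivial action. Let $A\subseteq E\times D$ be an invariant union of products of simplices such that each slice $A\cap(E\times\{b\})$ is a full subcomplex of $E$.

Consider a metric on $A$ which is continuous Riemannian on each cell. We call it {\bf $(C,\epsilon)$-split} if it is $C$-bilipschitz to the standard metric and the legs of $D$ have inner products of size at most $\epsilon$ with each other and with unit vectors tangent to $E$.

\begin{lem}\label{prod}
Given $C$, there are $C'$ and an even integer $m$ with the following property. For any family of $(C,\epsilon)$-split metrics and all large multiples $N$ of $m$, there is an invariant triangulation of $A$ with a family of linear placements which, scaled by $N$, are $(C',C'\epsilon+o(1))$-right.

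The slices over the vertices of $D[N]$ are subcomplexes. If $E$ is a rational subdivision of each of finitely many ordered $Q$-complexes $M$, we can arrange that these slices, as placed, subdivide the corresponding parts of each $M[N]$.
\end{lem}
\begin{proof}
We first extend the metric seen at one point to a flat metric on all of $E$. At $(x,b)\in A$ the Riemannian metric gives compatible flat metrics on the simplices of the slice that contain $x$. Their union is a full subcomplex of $E$, so on giving all other edges the same large length we obtain a flat metric on $E$. These metrics lie in the interior of a compact convex invariant set $\Theta'$ of flat metrics which depends only on $C$.

Near $(\theta,x,b)$ no further simplices are involved, and the prescribed edge lengths are continuous functions on closed sets, so they extend continuously. A partition of unity and averaging over $Q$ now give a family $g(\theta,x,b)\in\Theta'$, continuous in all variables, which agrees with the metric at $(x,b)$ on every simplex of the slice containing $x$.

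Let $V$ be the vertex set of $E$. For each simplex $\sigma$ let $T_\sigma$ be the torus of points in $(\R/m\Z)^V$ with support in $\sigma$ and coordinate sum zero, and let $T=\bigcup T_\sigma$. Each $g\in\Theta'$ gives a piecewise flat metric on $T$. In barycentric coordinates $x\mapsto Nx$ maps $E$ to $T$, multiplying lengths by $N$.

Triangulate $T$ invariantly so that the sets where a coordinate is an integer are subcomplexes. The hyperplanes defining $M[N]$ are given by rational linear forms in $Nx$. So for suitable $m$ they come from finitely many subtori, which we also make into subcomplexes.

As $\dim T<n$, Theorem \ref{sub} gives a subdivision of $T$ along with $\phi_g$ and $r_g\geq 0$ for $g\in\Theta'$. Pull this subdivision back to $E$, take its product with $D[N]$ and restrict to $A$. Place the vertex $(x,b)$ at
\[\big(x+N^{-1}(\phi_g(Nx)-Nx),\ b\big),\qquad g=g(\theta,x,b),\]
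where the difference is taken in the simplex of $T$ carrying $Nx$. Assign to it the value $r_g(Nx)+r(b)$, with $r(b)$ as at the end of Section 2.

On any one small simplex both $g$ and the metric vary by $o(1)$. After scaling by $N$ this simplex is therefore within $O(\epsilon)+o(1)$ of a simplex in an orthogonal product of two right complexes, taken from a compact set depending only on $C$. The last statement holds because $\phi_g$ preserves the simplices of $T$.
\end{proof}

We will apply this with $D$ an interval or a hexagon.

\begin{lem}\label{hex}
A plane disc $D$ bounded by six smooth arcs meeting at right angles has a smooth ordered triangulation in which the legs are everywhere orthogonal.
\end{lem}
\begin{proof}
First take the regular right angled hexagon centred at the origin $O$ of the Poincar\'e disc, with the Euclidean metric. Its mirrors cut it into twelve triangles $OXY$, with $X$ the midpoint of a side and $Y$ a corner. Use polar coordinates about the centre of the circle containing $XY$. The segment $OY$ makes an angle between $\pi/6$ and $\pi/4$ with the radial lines, so it has the form $(\rho(u),\varphi(u))$, $0\leq u\leq 1$, with $\rho'$ and $\varphi'$ nowhere zero. Then $(y_1,y_2)\mapsto(\rho(y_1),\varphi(y_2))$ parametrises $OXY$ with orthogonal legs, and we extend by reflection.

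Put a small copy of this hexagon inside $D$. Join three alternate sides of it to three alternate sides of $D$ by thin curvilinear rectangles. What remains is three more curvilinear rectangles. Each of the six rectangles meets the part already triangulated in just one side. Foliate it by arcs, starting with this side, ending with the opposite side and orthogonal to the other two. The orthogonal trajectories make it a product, and we use the product triangulation.
\end{proof}

\subsection{Removing shear}

The next lemma turns a sheared product into an almost orthogonal one without moving its ends. The tool is Kuiper's corrugation \cite{kui}. It is important that $C$ does not depend on $\epsilon$.

\begin{lem}\label{shear}
Let $F_\theta:K\times[0,1]\to P$ be a family of placements of a piece of $P$, which are $C^1$ on each cell and for which the carrier of $F_\theta(x,t)$ is independent of $t$. Suppose there is a family of continuous unit vector fields $\nu$ along $F$ which are tangent to the carriers, orthogonal to the $K$ directions and satisfy $\ip{\nu}{\partial_tF}>0$. Then there is $C$ such that for every $\epsilon>0$ there is a family of placements $F'_\theta$, equal to $F_\theta$ for $t=0,1$, which induce $(C,\epsilon)$-split metrics on $K\times[0,1]$.
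\end{lem}
\begin{proof}
Write $\partial_tF=c\nu+s$ with $s\perp\nu$. Take a fine invariant triangulation of $\Theta\times K\times[0,1]$. The open stars of the vertices $j$ of its barycentric subdivision are coloured by dimension $i(j)$. Stars of one colour are disjoint, and the number of colours is independent of the fineness. Let $\chi_j$ be a smooth equivariant partition of unity subordinate to the stars.

Let $c_j,\nu_j,s_j$ be the values at $j$. The two vectors are parallel to the carrier of $F(j)$, which is a face of the carrier of $F$ throughout the star. So small multiples of them can be added to $F$ on the support of $\chi_j$ without changing carriers. We will choose the triangulation, then $\delta$, then $\delta'$, and $\approx$ will denote an error which these choices make as small as we wish.

Choose smooth functions $\psi_i\geq 0$ of period 1 and mean 1, one for each colour, whose supports are disjoint and avoid $\Z$. Let $\hat\psi_i(u)=\int_0^u(\psi_i-1)$. For $1/\delta$ a large integer set
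\[F_1=F+\delta\sum_j\hat\psi_{i(j)}(t/\delta)\chi_js_j,\qquad \alpha_j=\psi_{i(j)}(t/\delta)\chi_j.\]
In the $K$ directions $dF_1\approx dF$, whereas $\partial_tF_1\approx c\nu+\sum\alpha_js_j$. At each point at most one $\alpha_j$ is non zero.

For $s_j\neq 0$ and $\alpha\geq 0$ put
\[a=c_j\nu_j+\alpha s_j,\quad b=-s_j/|s_j|,\quad \mu=(a+b)/2,\quad d=(a-b)/2.\]
As $\ip ab\leq 0$ we have $|\mu|\leq|d|$. So there is a unique $\rho\geq 0$ for which one period of the curve $u\mapsto u\mu+\rho\sin(2\pi u)d$ has length $|d|$. Let $\gamma$ be this curve parametrised at speed $|d|$ and let $W_j(\alpha,u)=\gamma(u)-u\mu$. This is periodic in $u$ and is zero when $\alpha=0$. The vectors
\[a+\partial_uW_j=\gamma'+d\quad\mbox{and}\quad b+\partial_uW_j=\gamma'-d\]
are orthogonal and are oriented like $a,b$. Both $W_j$ and $\partial_uW_j$ are continuous in $\alpha$. With a negligible error we make $W_j$ smooth and zero for $\alpha$ near 0.

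Let $p_j=\ip{F-F(j)}{b}+(1+|s_j|)t$, using the metric at $j$, and set
\[F'=F_1+\delta'\sum_jW_j(\alpha_j,p_j/\delta').\]
Where $\alpha_j\neq0$ we have $\partial_tp_j\approx 1$, so for $\xi$ tangent to $K$
\[\partial_tF'\approx a+\partial_uW_j,\qquad dF'(\xi)\approx dF(\xi)+\ip{dF(\xi)}{b}\,\partial_uW_j.\]
Up to a small error $dF(\xi)$ is a multiple of $b$ plus a vector orthogonal to both $a$ and $b$. Hence $\partial_tF'$ is almost orthogonal to $dF'(\xi)$, and orientations are preserved. The distortion introduced depends continuously on the two numbers $c_j$ and $\alpha_j|s_j|$. These lie in a compact set that is independent of our choices, and this gives $C$. Nothing has moved at $t=0,1$.
\end{proof}

\subsection{Cutting the complex into products}

We now prove Theorem \ref{sub} in dimension $n$. Replace $P$ by its barycentric subdivision, and let $f_0$ be the linear function whose value at a vertex is the dimension of the simplex it represents. Call a function on part of $P$ {\bf normal} if it is smooth on each simplex and its gradient at each point $x$, computed in any simplex, is tangent to the carrier of $x$. A smooth function of normal functions is normal. The constructions in Steps 1 to 3 depend smoothly on $\theta$.

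\medskip\noindent{\bf Step 1: a normal height function.}
Let $d$ be an invariant function, smooth on simplices, which is positive away from the vertices and is $1-x_v$ near each vertex $v$. By patching the vector fields $\sum_ux_u(f_0(u)-f_0(v))(u-v)$ on the open stars of the vertices $v$, we get an invariant field $\xi$ which is tangent to all simplices, is linear near each vertex and has $\xi f_0\geq cd$ for some $c>0$.

Starting with $f=f_0$, we treat the simplices $\tau$ of positive dimension in increasing order. We arrange that $f$ factors through the orthogonal projection $\pi$ to $\tau$ near each interior point of $\tau$. To do so we add
\[\beta\big(|x-\pi x|/(\eta\, d(\pi x))\big)\,\big(f(\pi x)-f(x)\big),\]
where $\beta$ is a cut off function equal to 1 near 0 and $\eta$ is small. This term vanishes near the faces already treated and is homogeneous of degree one about each vertex. The second factor and its $\xi$-derivative are $O(\eta d)$. The $\xi$-derivative of the first factor is bounded independently of $\eta$, because $\xi$ is tangent to $\tau$.

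We end with a function $f$ close to $f_0$, normal away from the vertices, with $f-f(v)$ homogeneous near $v$ and with $\xi f\geq cd/2$. Put $f_u=(1-u)f_0+uf$ and integrate the field $-(f-f_0)\xi/\xi f_u$ for $0\leq u\leq 1$. This gives a homeomorphism $\Psi$ with $f\circ\Psi=f_0$. It preserves each simplex, is a diffeomorphism of it away from the vertices and is homogeneous near them.

Scale all the metrics so that the balls of radius 4 about the vertices are disjoint, lie in these homogeneous regions and see $f$ vary by less than $1/4$.

\medskip\noindent{\bf Step 2: neighbourhoods of the critical levels.}
Fix an integer $0\leq i\leq n$. Let $S=f^{-1}(i)$, let $z$ be the signed distance to $S$ and let $\rho$ be the distance to the vertices in $S$. Away from these vertices, $\rho$ is normal where $\rho<4$, and $z$ is normal where $|z|\leq2\alpha\min(\rho,4)$ for some small $\alpha$. Let $\Sigma=S\cap\{\rho=1\}$. Near a vertex $v$ the points close to $S$ can be written
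\[v+y\omega+z\nu(\omega),\qquad \omega\in\Sigma,\]
where $\nu$ is the unit normal to $S$. Here $(y,z)$ are Euclidean coordinates on planes which are orthogonal to the $\Sigma$ directions.

Take $\eta$ much smaller than $\alpha$. Let $a$ be a smoothing of $\min(\rho-2,|z|-\eta)$ which differs from it only slightly and is non decreasing in $\rho$ and $|z|$. Put $U_i=\{a\leq0\}$. The set $U_i\cap\{\rho\geq1\}$ is the union of four pieces
\[\Sigma\times D,\qquad \Lambda^+\times[1,2],\qquad\Lambda^-\times[1,2],\qquad R\times[-\eta,\eta].\]
Here $D$ is the right angled hexagon in the $(y,z)$-plane given by $a\leq 0$, $\rho\geq 1$, $|z|\leq\alpha y$ and $y\leq3$. The sets $\Lambda^\pm$ are the parts of the unit spheres above and below the band $|z|<\alpha y$, and $R=S\cap\{\rho\geq3\}$. The three intervals are alternate sides of $D$. Some of the pieces may be empty.

Let $E$ be the union of $\Lambda^+$, $\Lambda^-$ and $R$ along their copies of $\Sigma$. Using $\Psi$, radial projection and a push across the band, we identify $E$ with the fixed $Q$-complex made from the corresponding linear pieces for $f_0$. Subdivide it barycentrically and triangulate $D$ by Lemma \ref{hex}. Then $U_i\cap\{\rho\geq1\}$ is a set $A\subseteq E\times D$ with a family of $(C,0)$-split metrics.

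Apply Lemma \ref{prod} with one large value of $N$, and smooth the dependence of the vertices on $\theta$. We obtain an ordered $Q$-complex $M_i$, smoothly placed on $U_i\cap\{\rho\geq1\}$. Its legs have lengths in bounded ratio and are as close to orthogonal as we please. By Section 2 we can therefore fix $M_i$ so that the following holds.

\smallskip\noindent$(*)$ For large even $N$ the straightened complex $M_i[N]$, scaled by $N$, has a family of weights for which its simplices lie in a compact set of centred simplices.

\medskip\noindent{\bf Step 3: the regions in between.}
Let $\Omega_i$ be the closed region between $U_i$ and $U_{i+1}$. Along its lower boundary $\nabla a$ is a non negative combination of $\nabla\rho$ and $\nabla z$, each of which has positive inner product with $\nabla f$ where it occurs. So $\nabla f$ enters $\Omega_i$ through the lower boundary, and likewise leaves through the upper one.

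Let $a'$ be the function defining $U_{i+1}$. Let $\zeta$ be non decreasing, equal to the identity near 0 and constant beyond a small positive number. Then
\[t=\frac{\zeta(a)e^{f}}{\zeta(a)e^{f}+\zeta(a')e^{-f}}\]
is normal on $\Omega_i$ and increases from 0 to 1, with positive derivative, along each flow line of $\nabla f$. Each flow line crosses $f=i+1/2$ once. Using $\Psi$ we get a product structure $\Phi_\theta:Y\times[0,1]\to\Omega_i$ with second coordinate $t$, where $Y=f_0^{-1}(i+1/2)$ is a complex of rational convex cells.

The two ends of $\Omega_i$ are triangulated by subcomplexes $M^0\subseteq M_i$ and $M^1\subseteq M_{i+1}$, which therefore have families of placements in $Y$. Deform each placement by moving $\theta$ along a straight line to $\theta_0$. Continue by the linear homotopy to a straightening on a fine rational subdivision, perturbed equivariantly to have rational vertices. This is a homotopy through placements since the derivatives change very little.

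We reach two rational triangulations of $Y$. They have a common invariant rational subdivision $K$, which we may take to be flag. Following the first deformation and then the reverse of the second gives placements $e_{\theta,t}:K\to Y$ which are smooth in $t$. The maps
\[F_\theta(x,t)=\Phi_\theta(e_{\theta,t}(x),t)\]
agree with the placements of $M^0$ and $M^1$ at the two ends. They satisfy the hypotheses of Lemma \ref{shear} with $\nu=\nabla t/|\nabla t|$.

\medskip\noindent{\bf Step 4: assembly.}
Take $C$ from Lemma \ref{shear}. Then take $C'$ and $m$ from Lemma \ref{prod} for $K\times[0,1]$, asking that the slices subdivide $M^0[N]$ and $M^1[N]$. We may use the same constants for all $i$. We still have to choose $\lambda$, $\kappa$, an integer $\ell$, the error $\epsilon$ (which determines $F'$) and $N$, in that order. All lengths are now scaled by $N$. The triangulation has four kinds of simplices.

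(a) On $U_i\cap\{\rho\geq1\}$ take the derived subdivision of the centred complex in $(*)$. It is right, with $r$ bounded independently of $N$, and we may assume $r\geq 0$. Use the weights $r+2\kappa e^{-r}$. These simplices are centred by Lemma \ref{cent}.

(b) Cone its inner boundary to the vertices of $P$. The vertices of this boundary are convex combinations of points at bounded distance from each other on a sphere of radius $N$. So Lemma \ref{cone} applies.

(c) On $K\times[\ell/N,1-\ell/N]$ take the triangulation of Lemma \ref{prod} for the metrics induced by $F'$, map it by $F'$ and straighten. Use the weights
\[r+e^{-r}-(1-2\lambda)\ell^2|\partial_tF'|^2,\]
with the last norm taken before scaling. The last term varies by $o(1)$ on each simplex, so these simplices are centred for small $\epsilon$ and large $N$.

(d) The layer $M^0[N]\times[0,\ell/N]$ now has the derived subdivision on the bottom and some subdivision on top. Triangulate each prism over a simplex $\tau$, in order of dimension, by coning its top and sides from $(c_\tau,0)$. Do the same at the other end. Each new simplex is the join of a chain $d=(c_{\tau_0},\dots,c_{\tau_k})$ on the bottom with a simplex $s\subseteq\tau_0$ on top, and $d$ is orthogonal to $\tau_0$.

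As $N\to\infty$ the pairs $(s,d)$ in (d) approach a compact set of pairs as in Lemma \ref{join}, and this set does not depend on $\ell$ or $\epsilon$. Take $\lambda$ and $h_0$ from that lemma, put $\kappa=\lambda/2$ and choose $\ell\geq Ch_0$. The top of a prism is displaced from the bottom by $\ell\,\partial_tF'+o(1)$. So each simplex in (d) is within $O(\ell\epsilon)+o(1)$ of one of the joins in Lemma \ref{join}, with $h=\ell|\partial_tF'|\in[h_0,C\ell]$. Hence it is centred when $\epsilon$ is small and $N$ is large.

In each case the same approximation shows that the simplices are correctly oriented. The abstract complex is independent of $\theta$ and admits the action of $Q$. We have thus found a family of centred linear placements, which proves Theorem \ref{sub}.\hspace*{\fill}$\Box$

\section{Complexes of tori}

\subsection{Unions of linear subspaces}

We are going to replace each simplex of a right complex by the whole of its linear span, and we must show that this creates no positive curvature. The local model is as follows.

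Let $n_1,\dots,n_k$ be independent unit vectors in a Euclidean space $V$, with pairwise non positive inner products. For $A\subseteq\{1,\dots,k\}$ let $N_A$ be the cone spanned by $\{n_i:i\in A\}$ and let $V_A=N_A^\perp$. Let $Z$ be the union of the cells $V_A\times N_A$ in $V\times V$, with its path metric. Its points are written $(x,y)$.

We use a standard fact. If $\ip p{n_i}\leq0$ for all $i\in A$, then the projection of $p$ to the span of $N_A$ is a non positive combination of these $n_i$. It follows that the remaining $n_j$ still have pairwise non positive inner products after projection to $V_A$. The end of the next proof is modelled on Moussong's argument \cite{mou}.

\begin{lem}\label{Z}
The space $Z$ is CAT(0).
\end{lem}
\begin{proof}
Consider the functions
\[b_i=|\ip x{n_i}|-\ip y{n_i}\qquad\mbox{and}\qquad b_p^\pm=\pm\ip xp-\ip yp,\]
where $p$ is any unit vector with all $\ip p{n_j}\leq 0$. They are 1-Lipschitz. We claim that they are convex whenever $Z$ is CAT(0).

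For $b_p^\pm$, let $A$ be minimal with $y\in N_A$ and write $p=p'+p''$ with $p''\in V_A$ and $p'\perp V_A$. Moving in the direction $(\mp p'',p')$ decreases the function at unit speed. By the fact above, $A$ keeps shrinking until $p'=0$. From then on we are moving parallel to the ray through $(\mp p,0)$, in a cell containing that ray. For $b_i$ we move in the same way with $p=n_i$ until $\ip x{n_i}=0$, and then parallel to the ray through $(0,n_i)$. In each case this path and the Lipschitz bound show that our function is the Busemann function of the ray, which proves the claim.

Now use induction on $\dim V$. Take a point $(x,y)\neq(0,0)$, with $A$ as before. Its tangent cone is the product of a Euclidean space with a smaller space of the same kind as $Z$. The latter is formed in $V_A$ (or in $x^\perp$ if $y=0$) from the projections of those $n_j$ with $j\notin A$ and $\ip x{n_j}=0$. So $Z$ is locally CAT(0) away from the origin. The derivative of $b_i$ at the point is a linear function on the Euclidean factor plus a non negative multiple of one of the functions above on the other factor. So $b_i$ is locally convex away from the origin.

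By \cite{bh} II.3.14 and II.5.4, it remains to rule out a closed geodesic $\gamma$ of length less than $2\pi$ in the link of the origin. Along $\gamma$ we have $b_i''+b_i\geq0$ in the sense of distributions. Where $b_i<0$ we must have $i\in A$, so $b_i$ is linear on the Euclidean factor and $b_i''+b_i=0$. If $b_i$ is ever negative, it is therefore negative on an arc of length $\pi$ and then positive on an arc of length at least $\pi$. This is impossible.

So every $b_i\geq 0$ on $\gamma$. At each point of $\gamma$ this gives $\ip y{n_i}\leq0$ for all $i\in A$, whence $|y|^2\leq0$. Thus $\gamma$ lies in the unit sphere of $V$, which has no closed geodesic this short.
\end{proof}

For a simplex $\sigma$ of a right complex $L$, let $V_\sigma$ be the space of real combinations of its vertices with coefficient sum zero. This is the Euclidean space of vectors parallel to $\sigma$. For a simplex $\rho$ let $O_\rho(L)=\bigcup_{\sigma\supseteq\rho}V_\sigma$, with its path metric. By the tangent cone of $L$ at $\rho$ we mean the one at an interior point.

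\begin{prop}\label{O}
If the tangent cone of $L$ at $\rho$ is CAT(0) then so is $O_\rho(L)$. If also $K$ is a subcomplex containing $\rho$ whose tangent cone at $\rho$ is convex in that of $L$, then $O_\rho(K)$ is convex in $O_\rho(L)$.
\end{prop}
\begin{proof}
Make $L$ centred using Lemma \ref{cent}. Let $D(\tau)$ be the dual cell of $\tau$, namely the subcomplex of the derived subdivision spanned by the $c_\sigma$ with $\sigma\supseteq\tau$. Within a simplex $\sigma\supseteq\tau$, it is the set of points whose least power is attained at all vertices of $\tau$. Put
\[Y=\bigcup_{\tau\supseteq\rho}V_\tau\times D(\tau).\]

Take $y\in D(\rho)$ and let $c_\sigma$ be the least vertex of its carrier in the derived subdivision. Then $y\in D(\tau)$ exactly when $\tau\subseteq\sigma$. Near $y$ the complex $L$ is the orthogonal product $V_\sigma\times D(\sigma)$, so $D(\sigma)$ is locally CAT(0) there. In this product $D(\tau)$ is $N_\tau\times D(\sigma)$, where $N_\tau$ is the cone on the outward normals to the facets of $\sigma$ containing $\tau$. So over a neighbourhood of $y$ the space $Y$ is modelled on $Z\times D(\sigma)$, where $Z$ is formed from the normals to the facets of $\sigma$ containing $\rho$.

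By Lemma \ref{Z}, $Y$ is locally CAT(0). It is complete and contractible, hence CAT(0). This remains true if all the dual cells are scaled by $s>0$. As $s\to0$ distances converge to those in $O_\rho(L)$, since a path made of finitely many segments lifts at a cost of $O(s)$. So $O_\rho(L)$ is CAT(0) by the four point condition (\cite{bh} II.1.11).

For the second part, double the closed star of $\rho$ in $L$ along its closed star in $K$. The result is a right complex whose tangent cone at $\rho$ is CAT(0). By the first part the double of $O_\rho(L)$ along $O_\rho(K)$ is CAT(0). Now $O_\rho(K)$ is the fixed set of an isometry of this double, so it is convex.
\end{proof}

\subsection{The level sets}

Call a connected right complex {\bf convex} if each of its tangent cones is a convex cone in a Euclidean space.

\begin{defn}
Let $L$ have vertex set $V$, and take $m>0$ and $k\notin m\Z$. Then $X_L(m,k)$ is the set of points of $(\R/m\Z)^V$ whose support is a simplex of $L$ and whose coordinate sum is $k$ modulo $m$.
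\end{defn}
This is a non critical level set of the Bestvina - Brady map on the Salvetti complex of $L$. It is a connected union of tori, one for each simplex $\sigma$, and we give each torus the flat metric of $V_\sigma$.

\begin{thm}\label{tori}
If $L$ is convex then $X_L(m,k)$ is locally CAT(0). The following maps are local isometries:\\
(i) the inclusion $X_K(m,k)\to X_L(m,k)$ for a locally convex subcomplex $K$;\\
(ii) the reduction $X_L(m,k)\to X_L(2,1)$, if $m$ is even and $k$ is odd.
\end{thm}
\begin{proof}
Every point has non empty support $\rho$, and its tangent cone is $O_\rho(L)$. So the first statement and (i) follow from Proposition \ref{O}.

The derivative of (ii) is an inclusion $O_{\rho'}(L)\subseteq O_\rho(L)$ with $\rho\subseteq\rho'$. To see that the image is convex we may assume $\rho'=\rho\cup\{v\}$. By Proposition \ref{O} we need the star of $\rho'$ to be convex in the tangent cone at $\rho$ (compare \cite{adb}).

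On this cone consider the barycentric coordinate $x_v$. Its normal derivative from a facet containing $v$ into an adjacent simplex is non positive, since no dihedral angle is obtuse. So $x_v$ is locally concave where it is positive. The set $\{x_v\geq1\}$ is then closed, connected and locally convex in a Euclidean space, hence convex. The star is the closure of the nested union of its positive multiples, so is convex too.
\end{proof}

\section{Virtually CAT(0) groups}

From now on $Q=\langle q\rangle$ is cyclic of order 6. If $Q$ acts on a connected complex $Y$, let $\Gamma(Y)$ be the group of lifts of elements of $Q$ to the universal cover. This is an extension of $\pi_1(Y)$ by $Q$. An equivariant map induces a homomorphism of these groups, which is defined up to conjugacy. We call an element of $\Gamma(Y)$ {\bf special} if it has finite order and lies over $q$.

\subsection{A convex complex with no fixed point}

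\begin{prop}\label{L}
There is a convex right complex $L^+$ with a locally convex subcomplex $L$, both of them derived subdivisions, and an order preserving simplicial action of $Q$ on the pair such that:\\
(i) $Q$ fixes a vertex $c$ of $L^+$ but preserves no simplex of $L$;\\
(ii) some $Q$-invariant map $L^+\to S^1$ is a homotopy equivalence on both $L^+$ and $L$.
\end{prop}
\begin{proof}
We begin with the construction of \cite{cf}. Let $q$ act on the unit sphere of $\mathbb C^2$ by $(z_1,z_2)\mapsto(-z_1,e^{2\pi i/3}z_2)$, which fixes no point. The map $(z_1^3,z_2^4)$, normalised, is equivariant of degree 12. Altering a map near a free orbit changes its degree by any multiple of 6, so there is an equivariant map of degree 0. The mapping torus of an equivariant simplicial approximation is a finite 4-dimensional $Q$-complex $T$ with no fixed point. It has an invariant piecewise linear map $u:T\to S^1$ which is a homotopy equivalence.

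Let $V$ be the vertex set of $T$, which we may assume is large. Embed $T$ in $B^+=S^1\times[-2,2]^V$ by $x\mapsto(u(x),x)$. Here $Q$ permutes the coordinates, so it has fixed points in $B^+$. An invariant regular neighbourhood $B$ of $T$ has none.

A regular neighbourhood $B^-$ of a generating circle in the interior of $B$ is the product of $S^1$ and a cube. By general position the regions between $B^-$ and $B$, and between $B$ and $B^+$, are $h$-cobordisms with fundamental group $\Z$. As the Whitehead group of $\Z$ vanishes, they are products by the $s$-cobordism theorem (\cite{rs} Chapter 6). Thus $(B^+,B)$ is piecewise linearly homeomorphic to $(S^1\times[-2,2]^V,S^1\times[-1,1]^V)$.

Pull back the product metric by this homeomorphism. The result is a flat metric $\theta$ on some invariant triangulation $P$ of $B^+$ in which $B$ and a fixed point are subcomplexes. Apply Theorem \ref{sub} to the $Q$-orbit of $\theta$. Let $L^+$ be $M$ with the metric pulled back from $\theta$ by $\phi_\theta$, and let $L$ be the part subdividing $B$.
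\end{proof}

Note that $Q$ does not act on $L$ by isometries.

For $\lambda>1$ let $W_\lambda=L\times L^+$ with the diagonal action, where lengths in the second factor are scaled by $\sqrt{\lambda^2-1}$. This is a convex right flag complex with no invariant simplex. It contains two invariant locally convex copies of $L$. One is $L\times\{c\}$. The other is the diagonal, on which all lengths are multiplied by $\lambda$. By (ii) we have $\Gamma(L)=\Z\times Q$ and $\Gamma(W_\lambda)=\Z^2\times Q$, so each of these groups has exactly one special element.

\subsection{Heights}

Let $K$ be $L$ or $W_\lambda$. Then $Q$ acts on $X=X_K(m,k)$ by permuting coordinates. For $h\equiv k$ modulo $m$, there is an equivariant map $j_h:K\to X$ given in barycentric coordinates by $x\mapsto hx$. Let $\sigma_h\in\Gamma(X)$ be the image of the special element of $\Gamma(K)$. The following invariant is the one used in \cite{ln} and \cite{leary}.

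\begin{lem}\label{ht}
Each conjugacy class of special elements of $\Gamma(X)$ has a height in $k+m\Z$, and $\sigma_h$ has height $h$. Heights are preserved by the maps in Theorem \ref{tori} between these spaces, and are multiplied by $\lambda$ under the map $y\mapsto\lambda y$ from $X_K(m,k)$ to $X_K(\lambda m,\lambda k)$.
\end{lem}
\begin{proof}
Let $S\supseteq X$ be the Salvetti complex, consisting of all points of $(\R/m\Z)^V$ whose support is a simplex or is empty. As $K$ is flag, the universal cover $\tilde S$ is a CAT(0) cube complex, and $\Gamma(X)$ acts on it by isometries. The only point of $S$ fixed by $q$ is 0, because $K$ has no invariant simplex. So the fixed set in $\tilde S$ of a special element is non empty, convex and discrete. It is therefore a single lift $p$ of 0.

Lift the coordinate sum to $\varphi:\tilde S\to\R$. This is constant on the image of $\tilde X$, so it is invariant under $\Gamma(X)$. Define the height to be $\varphi(\tilde X)-\varphi(p)$. It is a conjugacy invariant. The maps $x\mapsto sx$, with $s$ running from $h$ to 0, form an equivariant homotopy in $S$ from $j_h$ to the constant map, and so $\sigma_h$ has height $h$. The last statement holds because each map extends equivariantly to the Salvetti complexes.
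\end{proof}

Define an {\bf instruction} to be a triple $(m,k,\lambda)$ with $\lambda>1$, where $m,\lambda m$ are positive even integers and $k,\lambda k$ are odd integers. A finite list of instructions generates an equivalence relation on the odd integers, by declaring that $h\sim\lambda h$ whenever $h\equiv k$ modulo $m$.

\begin{thm}\label{realise}
For any finite list of instructions there is a compact locally CAT(0) space $Y$ with an action of $Q$, containing $X_L(2,1)$ as an invariant subspace, such that $\sigma_h$ and $\sigma_{h'}$ are conjugate in $\Gamma(Y)$ if and only if $h\sim h'$.
\end{thm}
\begin{proof}
We build a graph of spaces. It has a central vertex space $X_L(2,1)$ and, for each instruction, a vertex space $X_{W_\lambda}(m,k)$ joined to the central one by two edges. The first edge space is $X_{L\times\{c\}}(m,k)=X_L(m,k)$. The second is the subspace given by the diagonal, which $y\mapsto\lambda y$ identifies \emph{isometrically} with $X_L(\lambda m,\lambda k)$. Each is included in $X_{W_\lambda}(m,k)$ and is mapped to $X_L(2,1)$ by reduction.

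All the attaching maps are local isometries by Theorem \ref{tori}. So the total space $Y$ is locally CAT(0) by \cite{bh} II.11.13. The maps are also equivariant. Hence $Q$ acts on $Y$, and $\Gamma(Y)$ is the fundamental group of the graph of groups obtained by applying $\Gamma$ to each vertex and edge space.

Suppose that $h\equiv k$ modulo $m$. The restrictions of $j_h:W_\lambda\to X_{W_\lambda}(m,k)$ to the two copies of $L$ give $j_h$ and $j_{\lambda h}$ in the central space. As $\Gamma(W_\lambda)$ has only one special element, $\sigma_h$ is conjugate to $\sigma_{\lambda h}$.

Conversely, a special element has a height at every vertex and edge of the Bass - Serre tree that it fixes. If $\sigma_h$ is conjugate to $\sigma_{h'}$ then it fixes two central vertices at which its heights are $h$ and $h'$. It therefore fixes the path between them, on which central and non central vertices alternate. At a vertex for the instruction $(m,k,\lambda)$ its height is some $g\equiv k$ modulo $m$. By Lemma \ref{ht} its height at each of the two neighbours is $g$ or $\lambda g$. Thus $h\sim h'$.
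\end{proof}

\subsection{The conjugacy problem}

\begin{thm}\label{main}
There is a group $G=H\rtimes\langle\sigma\rangle$, where $H$ is the fundamental group of a compact locally CAT(0) piecewise Euclidean complex and $\sigma$ has order 6, such that no algorithm decides which elements of $G$ are conjugate to $\sigma$. Moreover $G$ has infinitely many conjugacy classes of elements of order 6.
\end{thm}
\begin{proof}
By \cite{min} there is a deterministic machine with two registers for which it is undecidable which starting configurations lead to the halting state. Each move depends only on the state and on which registers are zero, and changes a register by at most 1. We may assume that the machine empties both registers before halting.

Assign a different prime $p_s>5$ to each state $s$, and encode the configuration $(s,a,b)$ as $p_s3^a5^b$. Let $h_*$ be the code of the halting configuration and let $m=30\prod p_s$. An odd residue $k$ modulo $m$ which is divisible by exactly one $p_s$, with $s$ not the halting state, determines a move. This move multiplies the code by a rational number $\lambda$, with $\lambda m$ an even integer and $\lambda k$ an odd integer. We take the instruction $(m,k,\lambda)$ if $\lambda>1$ and $(\lambda m,\lambda k,1/\lambda)$ if $\lambda<1$.

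The moves define a partial function on the odd integers, and two integers are equivalent exactly when their forward orbits meet. As $h_*$ has no successor, a configuration halts if and only if its code is equivalent to $h_*$.

Take $Y$ from Theorem \ref{realise} and put $G=\Gamma(Y)$, $H=\pi_1(Y)$ and $\sigma=\sigma_{h_*}$. As $H$ is torsion free, each $\sigma_h$ has order 6 and $G=H\rtimes\langle\sigma\rangle$. The special element of $\Gamma(L)$ is represented by a fixed edge path from a vertex $v$ to $qv$. So $\sigma_h$ is represented by the image of this path under $j_h$, from which we can compute a word for it. An algorithm deciding conjugacy with $\sigma$ would therefore decide halting.

Finally each power of a prime not dividing $m$ is equivalent only to itself, which gives infinitely many conjugacy classes.
\end{proof}

Torsion is not essential for the first conclusion.

\begin{co}\label{tf}
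There is a torsion free group with a finite classifying space and unsolvable conjugacy problem which has a CAT(0) subgroup of index 6.
\end{co}
\begin{proof}
Let $G'$ consist of the pairs $(g,n)\in G\times\Z$ with $g$ lying over $q^n$. Then $G'\cong H\rtimes\Z$ has a finite classifying space, and it contains the CAT(0) group $H\times6\Z$ with index 6. As $G'$ maps onto $G$, the elements $(\sigma_h,1)$ and $(\sigma,1)$ are conjugate in $G'$ exactly when $\sigma_h$ and $\sigma$ are conjugate in $G$.
\end{proof}

\begin{co}\label{nogo}
Suppose that a property of finitely generated groups holds for all CAT(0) groups and is invariant under commensurability, or under quasi-isometry. Then it implies neither solvability of the conjugacy problem nor finiteness of the number of conjugacy classes of finite subgroups. In particular neither the CAT(0) groups nor the semihyperbolic groups are closed under finite extensions.
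\end{co}
\begin{proof}
Such a property holds for the group $G$ of Theorem \ref{main}. CAT(0) groups are semihyperbolic, and semihyperbolic groups have solvable conjugacy problem by \cite{ab}.
\end{proof}

The fixed point free action in Proposition \ref{L} cannot exist for a group of prime power order, by Smith theory, so our method says nothing about extensions of index 2. Nor do we know whether $H$ can be chosen to be biautomatic or hierarchically hyperbolic.

\end{document}
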